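\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\bK}{\mathbb K}
\newcommand{\bV}{\mathbb V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ms}{\mathsf}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Two-fluid Euler-Maxwell limit for all time]{Two-fluid Euler-Maxwell limit for all time of the two-species Vlasov-Maxwell-Boltzmann system}
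\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the compressible two-fluid Euler-Maxwell system from the two-species hard-sphere Vlasov-Maxwell-Boltzmann system in $\R^3$, on the whole time interval $[0,\infty)$. Collisions have frequency $1/\ep$ within each species and frequency $O(\ep)$ between the species. For small irrotational data whose amplitude does not depend on the Knudsen number $\ep$, the kinetic solution is global and converges to the fluid solution uniformly in space and time. It also remains within $O(\ep)$, in Sobolev norms and for all time, of an explicitly damped Euler-Maxwell flow. Any two distinct masses are allowed, provided the sound speeds are below the speed of light. For equal masses the statement is false. The main step is a proof of global regularity for the two-fluid system that is uniform in the damping.
\end{abstract}

\maketitle
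\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider a dilute plasma in which both the ions ($j=1$) and the electrons ($j=2$) move. With $\{j,l\}=\{1,2\}$, it is described by the two-species Vlasov-Maxwell-Boltzmann (VMB) system
\begin{equation}\label{VMB}
\left\{\begin{aligned}
&\partial_tF_j+v\cdot\nabla_xF_j+z_j\Big(E+\frac vc\times B\Big)\cdot\nabla_vF_j
=\frac1\ep Q_{jj}(F_j,F_j)+\kappa\ep\, Q_{jl}(F_j,F_l),\\
&\partial_tE-c\nabla\times B=-\sum_jz_j\int vF_j\,dv,\qquad \partial_tB+c\nabla\times E=0,\\
&\nabla\cdot E=\sum_jz_j\int F_j\,dv,\qquad\nabla\cdot B=0.
\end{aligned}\right.
\end{equation}
Here $x,v\in\R^3$, and $F_j(t,x,v)\ge0$ is the mass distribution of particles with mass $m_j$ and charge per unit mass $z_j\neq0$. The speed of light is $c$, the Knudsen number is $\ep$, and $\kappa\in[0,1]$ may depend on $\ep$. The collisions are those of hard spheres:
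\begin{gather*}
Q_{jl}(F,G)(v)=\frac{b_{jl}}{m_l}\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\{F(v')G(v'_*)-F(v)G(v_*)\}\,d\omega\,dv_*,\\
v'=v-\frac{2m_l}{m_j+m_l}((v-v_*)\cdot\omega)\omega,\qquad
v_*'=v_*+\frac{2m_j}{m_j+m_l}((v-v_*)\cdot\omega)\omega,
\end{gather*}
with $b_{jl}=b_{lj}>0$, and the same formulas with $l=j$ define $Q_{jj}$. We work near the neutral equilibrium
\[
\mu_j=\rho_j^*\Big(\frac{m_j}{2\pi}\Big)^{3/2}e^{-m_j|v|^2/2},\qquad z_1\rho_1^*+z_2\rho_2^*=0,\qquad E=B=0.
\]
The only restriction on the physical constants concerns the sound speeds $c_j=\sqrt{5/(3m_j)}$:
\begin{equation}\label{speeds}
c_1<c_2<c_3:=c.
\end{equation}

The formal limit of \eqref{VMB} as $\ep\to0$ is the two-fluid Euler-Maxwell system
\begin{equation}\label{EM}
\left\{\begin{aligned}
&\partial_t\rho_j+\nabla\cdot(\rho_ju_j)=0,\qquad \partial_tS_j+u_j\cdot\nabla S_j=0,\\
&\partial_tu_j+u_j\cdot\nabla u_j+\rho_j^{-1}\nabla(\rho_j\theta_j)=z_j\Big(E+\frac{u_j}c\times B\Big),\\
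&\partial_tE-c\nabla\times B=-\sum_jz_j\rho_ju_j,\qquad\partial_tB+c\nabla\times E=0,
\end{aligned}\right.
\end{equation}
where $\theta_j=m_j^{-1}(\rho_je^{S_j}/\rho_j^*)^{2/3}$. Its flow preserves the Gauss law and the class of isentropic irrotational states:
\begin{equation}\label{con}
\nabla\cdot E=\sum_jz_j\rho_j,\qquad S_j=0,\qquad \nabla\times u_j+\frac{z_j}cB=0.
\end{equation}
Two fluids can appear in the limit only if collisions between the species are rarer than those within a species, since otherwise the velocities and the temperatures coincide. The scaling in \eqref{VMB} is the regime of very weak interspecies collisions of Ars\'enio and Saint-Raymond \cite{ASR}. In it, friction and viscosity act on the same time scale $1/\ep$.

For fixed $\ep$, global classical solutions of the VMB system near Maxwellians go back to Guo \cite{Guo03} and Strain \cite{Strain}; see also Duan \cite{Duan}. These results rest on dissipation, and the amplitude they allow tends to zero with $\ep$. Global smooth solutions of the fluid models rest on dispersion. They were constructed for the Euler-Poisson system by Guo \cite{Guo98} and Guo-Pausader \cite{GP}, and for the one-fluid Euler-Maxwell system by Germain-Masmoudi \cite{GM} and Ionescu-Pausader \cite{IP}. The two-fluid system is considerably harder, because it carries ion sound waves with degenerate dispersion. It was solved by Guo-Ionescu-Pausader \cite{GIP}, for mass ratio at most $10^{-3}$ and in a range of the other parameters.

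The compressible Euler limit of the Boltzmann equation was justified locally in time by Caflisch \cite{Caf}. For plasmas the limit is known on longer intervals. Guo-Jang \cite{GJ} treated the Vlasov-Poisson-Boltzmann system, and Guo-Xiao \cite{GX} the relativistic one-species VMB system. Our starting point is the work of Duan-Yang-Yu \cite{DYY}. They obtained the Euler-Maxwell limit of the classical VMB system for electrons in a fixed ion background, up to times of order $\ep^{-1/4}$. Lei-Liu-Xiao-Zhao \cite{LLXZ} treated one species with Landau or non-cutoff collisions, reaching the time $\ep^{-1/3}$ in the Landau case. Hilbert expansions have recently been justified for the ionic \cite{LW} and the two-species \cite{LWW} Vlasov-Poisson-Boltzmann systems. In these works the interval of validity is finite for each $\ep$. At the fluid level, Rousset-Sun \cite{RS} constructed global solutions of the one-fluid isentropic Navier-Stokes-Poisson system uniformly in the viscosity.

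In this paper we let the ions move, and we remove the restriction on time. We show that for small data satisfying \eqref{con}, of size independent of $\ep$, the solution of \eqref{VMB} exists for all $t\ge0$ and converges to the solution of \eqref{EM} uniformly on $[0,\infty)\times\R^3$. We know of no earlier rigorous derivation of the two-fluid system \eqref{EM} from the VMB system.

Section \ref{s2} sets up the macro-micro decomposition. Section \ref{s3} states the main result, Theorem \ref{main}, and describes its proof. Section \ref{s4} studies the linear waves and their resonances. Section \ref{s5} contains the nonlinear dispersive estimates, and Section \ref{s6} the kinetic energy estimates. The theorem is proved in Section \ref{s7}.

\medskip
\noindent{\it Notations.}
For pairs $f=(f_1,f_2)$ we use $\la f,g\ra=\sum_jm_j^{-1}\int f_jg_j\,dv$ with norm $|\cdot|_2$, and we set $|f|_\nu=|\la v\ra^{1/2}f|_2$ and $|f|_{1/\nu}=|\la v\ra^{-1/2}f|_2$. Integration in $x$ gives $(\cdot,\cdot)$, $\|\cdot\|$, $\|\cdot\|_\nu$ and $\|\cdot\|_{1/\nu}$. The first two are also used in $L^2(\R^3_x)$. We write $\nabla=\nabla_x$, $\partial^\alpha_\beta=\partial_x^\alpha\partial_v^\beta$ and $\|f\|_N^2=\sum_{|\alpha|+|\beta|\le N}\|\partial^\alpha_\beta f\|^2$, and define $\|f\|_{N,\nu}$, $\|f\|_{N,1/\nu}$ likewise. The subscript $N'$ in place of $N$ means that the terms with $|\alpha|=N$ are left out.

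The letter $Y$ stands for any of the vector fields $\partial_{x_p}$ and $x_p\partial_{x_q}-x_q\partial_{x_p}$, and $Y^n$ for all products of $n$ of them. We set
\[
\|f\|_{\cH^{n,r}}=\sum_{p\le n}\|\la x\ra^rY^pf\|,\qquad\cH^n=\cH^{n,0}.
\]
A \emph{symbol of order} $p\in\{0,1,\dots\}$ is a smooth matrix function on $\R^3\setminus\{0\}$ with $|\partial^\alpha a(\xi)|\le C_\alpha\la\xi\ra^p|\xi|^{-|\alpha|}$. Its Fourier multiplier is written $a(D)$ or simply $a$. We fix a smooth even cutoff $0\le\varphi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The constants $C$, $c_0>0$ and those in $\ls$, $\approx$ do not depend on $t$, $\ep$, $\kappa$ or the size of the data.

\section{Macro-micro decomposition}\label{s2}

Let $\varrho_j=\rho_j-\rho_j^*$, $V=(\varrho_j,u_j,S_j)_{j=1,2}\in\R^{10}$ and $U=(V,E,B)\in\R^{16}$. We call $V$ the fluid part of $U$ and identify it with $(V,0,0)$. Functions of $V$ are also regarded as functions of $U$. In these variables the conditions \eqref{con} are \emph{linear}. The local Maxwellian is
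\[
(M_V)_j=\frac{\rho_j}{(2\pi\theta_j)^{3/2}}\exp\Big(-\frac{|v-u_j|^2}{2\theta_j}\Big).
\]
Near $V=0$ the map $\ms M(V)=M_V/\sqrt\mu$ is smooth with values in the Schwartz class. Its differential $\ell=\ms M'(0)$ is
\[
(\ell V)_j=\Big\{\frac{\varrho_j}{\rho_j^*}+m_ju_j\cdot v+\frac{m_j|v|^2-3}2\vartheta_j\Big\}\sqrt{\mu_j},\qquad
\vartheta_j=\frac23\Big(\frac{\varrho_j}{\rho_j^*}+S_j\Big).
\]
We give $\R^{16}$ the Euclidean norm $|U|^2=|\ell V|_2^2+|E|^2+|B|^2$. Then $\ell^*\ell=I$, and $P=\ell\ell^*$ is an orthogonal projection. The mismatch between the species is measured by
\[
[V]=(u_1-u_2,\vartheta_1-\vartheta_2).
\]

We write \eqref{EM} as $\partial_tU=\ms E(U)=\bA U+\ms N(U)$, where $\bA$ is the linear part. The system is symmetrized by the matrix $A_0(V)$ of the quadratic form
\begin{equation}\label{A0}
\sum_j\Big\{\frac{\theta_j}{\rho_j}\dot\varrho_j^2+\rho_j|\dot u_j|^2+\frac23\rho_j\theta_j\Big(\dot S_j+\frac{\dot\varrho_j}{\rho_j}\Big)^2\Big\}+|\dot E|^2+|\dot B|^2.
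\end{equation}
With our choice of norm, $A_0(0)=I$ and $\bA$ is skew-adjoint.

The collision terms within and between the species are
\[
\Gamma(f,g)_j=\frac{Q_{jj}(\sqrt{\mu_j}f_j,\sqrt{\mu_j}g_j)}{\sqrt{\mu_j}},\qquad
\Gamma_\times(f,g)_j=\frac{Q_{jl}(\sqrt{\mu_j}f_j,\sqrt{\mu_l}g_l)}{\sqrt{\mu_j}}.
\]
Let $L$ and $L_\times$ be their linearizations at $\sqrt\mu$. We also need
\begin{gather*}
L_Vg=\Gamma(\ms M(V),g)+\Gamma(g,\ms M(V)),\qquad \ms C(V,g)=\Gamma_\times(\ms M(V)+g,\ms M(V)+g),\\
\ms m(V)=(\ell^*\ms M'(V))^{-1}\ell^*,\qquad \ms p(V)=I-\ms M'(V)\ms m(V),\\
\ms q(V)\nabla V=\ms p(V)(v\cdot\nabla\ms M(V)),\qquad \ms b(V)=\ms m(V)\ms C(V,0),\\
(\ms F(E,B)g)_j=z_j\Big(E+\frac vc\times B\Big)\cdot\nabla_vg_j-\frac{z_jm_j}2E\cdot v\,g_j.
\end{gather*}
Note that $\ms m(0)=\ell^*$ and $\ms p(0)=I-P$.

Following Liu-Yang-Yu \cite{LYY}, applied to each species, we write
\[
F=M_V+\sqrt\mu\,g,\qquad Pg=0.
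\]
The Lorentz force maps $\ms M(V)$ into the range of $\ms M'(V)$, and it preserves the condition $Pg=0$. Applying $\ms m(V)$ and $\ms p(V)$, we find that the evolution equations in \eqref{VMB} are equivalent to
\begin{gather}
\partial_tU=\ms E(U)-\ms m(V)(v\cdot\nabla g)+\kappa\ep\,\ms m(V)\ms C(V,g),\label{mac}\\
\partial_tg+\ms p(V)(v\cdot\nabla g)+\ms q(V)\nabla V+\ms F(E,B)g
=\frac{L_Vg+\Gamma(g,g)}\ep+\kappa\ep\,\ms p(V)\ms C(V,g).\label{mic}
\end{gather}

\begin{lemma}\label{coll}
For $|V|$ small the following statements hold.
\begin{itemize}
\item[(i)] $L$ is symmetric, $LP=0$, and $-\la Lg,g\ra\ge c_0|(I-P)g|_\nu^2$. For $p\ge1$,
\[
-\sum_{|\beta|=p}\la\partial_\beta Lg,\partial_\beta g\ra\ge c_0\sum_{|\beta|=p}|\partial_\beta g|_\nu^2-C\sum_{|\beta|<p}|\partial_\beta g|_\nu^2.
\]
\item[(ii)] $\Psi(V)=L_V^{-1}\ms q(V)$, with the inverse taken in $\ker P$, is a smooth function of $V$ with values in the Schwartz class.
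\item[(iii)] We have $|\ell^*\Gamma_\times(f,g)|\ls|f|_2|g|_2$ and
\[
|\partial_\beta(\Gamma,\Gamma_\times)(f,g)|_{1/\nu}\ls\sum_{\beta_1+\beta_2\le\beta}
\big(|\partial_{\beta_1}f|_2|\partial_{\beta_2}g|_\nu+|\partial_{\beta_1}f|_\nu|\partial_{\beta_2}g|_2\big).
\]
\item[(iv)] $L_\times$ is symmetric and non-positive, $L_\times\ell V$ depends only on $[V]$, and $-\la L_\times\ell V,\ell V\ra\approx|[V]|^2$.
\item[(v)] $\la A_0(V)\ms b(V),V\ra\le-c_0|[V]|^2+C|V|^4$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is classical; see \cite{Guo03}. Part (ii) follows by translation and scaling in $v$ from the Gaussian decay of the Burnett functions and of all their derivatives; see \cite[Section 4.2]{DYY}.

The first bound in (iii) is immediate from the weak form of $Q_{jl}$. For the second, the integrand of $\Gamma_\times(f,g)_j$ is a multiple of
\[
|(v-v_*)\cdot\omega|\sqrt{\mu_l(v_*)}\{f_j(v')g_l(v_*')-f_j(v)g_l(v_*)\}.
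\]
With $v_*-v$ as the integration variable, $\partial_\beta$ is distributed over $\sqrt{\mu_l}$, $f$ and $g$. We then use the Cauchy-Schwarz inequality and the measure preserving change $(v,v_*)\mapsto(v',v_*')$. The same argument applies to $\Gamma$, and it bounds the gain and loss parts separately.

For (iv), put $\phi_j=f_j/\sqrt{\mu_j}$. The usual symmetrization gives
\[
-\la L_\times f,f\ra=\frac{b_{12}}{2m_1m_2}\int|(v-v_*)\cdot\omega|\mu_1(v)\mu_2(v_*)\{\phi_1(v')+\phi_2(v_*')-\phi_1(v)-\phi_2(v_*)\}^2,
\]
together with its polarized form. For $f=\ell V$, conservation of momentum and energy reduces the bracket to
\[
m_1(u_1-u_2)\cdot(v'-v)+\tfrac12m_1(\vartheta_1-\vartheta_2)(|v'|^2-|v|^2).
\]
This vanishes identically only if $[V]=0$.

For (v), note that $\ms b'(0)=\ell^*L_\times\ell$. Moreover $\ms b$ vanishes on the manifold $\{u_1=u_2,\ m_1\theta_1=m_2\theta_2\}$, whose tangent space at $0$ is $\{[V]=0\}$. If $[V]=0$, choose $V'$ on the manifold with $V-V'=O(|V|^2)$. Then $\ms b(V)=\ms b'(0)(V-V')+O(|V|^3)$. Since $\ms b'(0)$ is symmetric and annihilates $V$, we get $\la A_0\ms b,V\ra=O(|V|^4)$. So the cubic Taylor term of $\la A_0\ms b,V\ra$ vanishes on $\{[V]=0\}$, and it is therefore $O(|[V]||V|^2)$. Now use (iv) and Young's inequality.
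\end{proof}

Let $\Xi(\xi)V=(I-P)(\ii v\cdot\xi\,\ell V)$. Computing Gaussian moments gives $|\Xi V|_2\approx|\xi||(u,\vartheta)|$. The linear effects of viscosity, heat conduction and friction are described by
\begin{equation}\label{visc}
\bV(\xi)=-\Xi^*L^{-1}\Xi-\kappa\,\ell^*L_\times\ell,\qquad
\la\bV U,U\ra\approx|\xi|^2|(u,\vartheta)|^2+\kappa|[V]|^2.
\end{equation}
The matrix $\bV$ is extended by zero to $(E,B)$. By conservation of mass, the $\varrho_j$-components of $\bV U$ vanish.

\section{Main results}\label{s3}

\subsection{Smooth solutions for a damped Euler-Maxwell system}
Let $k=|\xi|$, $\varpi_j=z_j\sqrt{\rho_j^*}$, $\omega_p=|\varpi|$ and $\mathbf C=\mathrm{diag}(c_1^2,c_2^2)$. Consider $\partial_tU=\bA U$ under the conditions \eqref{con}. The longitudinal parts $y_j$ of $\sqrt{\rho_j^*}\,\hat u_j$ solve
\begin{equation}\label{long}
\partial_t^2y+(k^2\mathbf C+\varpi\varpi^T)y=0.
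\end{equation}
Let $\lambda_1(k)^2<\lambda_2(k)^2$ be the eigenvalues of this matrix. They correspond to ion sound waves and Langmuir waves. The transverse parts are light waves, with frequency $\lambda_3(k)=(\omega_p^2+c^2k^2)^{1/2}$. For $k>0$ we have $0<\lambda_1<\lambda_2<\lambda_3$.

Set $\lambda_{-\sigma}=-\lambda_\sigma$, $\lambda_0=0$ and $\Lambda_\sigma(\xi)=\lambda_\sigma(|\xi|)$. Let $\Pi_\sigma(\xi)$ be the orthogonal projection onto the eigenspace of $\bA(\xi)$ for the eigenvalue $\ii\Lambda_\sigma$. Unless stated otherwise, $\sigma$ ranges over $\{\pm1,\pm2,\pm3\}$. We average $\bV$ along the linear flow and consider
\begin{equation}\label{dEM}
\partial_tW=\ms E(W)-\ep\bD W,\qquad W(0)=W_{\rm in},\qquad\bD=\sum_\sigma\Pi_\sigma\bV\Pi_\sigma.
\end{equation}
For $\ep=0$ this is \eqref{EM}. Unlike $\bV$, the operator $\bD$ preserves \eqref{con}.

\begin{proposition}\label{fluid}
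Assume \eqref{speeds} and let $N\ge6$. There are $N_0\ge N+20$ and $\eta_0>0$ with the following property. Let $W_{\rm in}$ satisfy \eqref{con} and
\begin{equation}\label{data}
\|W_{\rm in}\|_{\cH^{N_0}}+\|\la x\ra W_{\rm in}\|\le\eta\le\eta_0.
\end{equation}
Then for all $\ep,\kappa\in[0,1]$ the problem \eqref{dEM} has a unique global solution $W=W^\ep$ satisfying \eqref{con}, and
\begin{gather}
\sup_{t\ge0}\|W\|_{\cH^{N_0}}^2+\ep\int_0^\infty\|\bD^{1/2}W\|_{H^{N_0}}^2\,dt\ls\eta^2,\label{f1}\\
\int_0^\infty\|a(D)W\|_{L^\infty}\,dt\ls_a\eta,\qquad\|W(t)\|_{L^\infty}\ls\eta(1+t)^{-1/2},\label{f2}
\end{gather}
for every symbol $a$ of order at most $N+10$.
\end{proposition}

\subsection{Perturbation and energy functionals}
We compare the kinetic solution with
\begin{equation}\label{app}
\bar U=W^\ep+\ep\bK W^\ep,\qquad\bar g=\ep\Psi(\bar V)\nabla\bar V,\qquad
\bK=\sum_\sigma\sum_{\substack{|\tau|\le3\\ \tau\ne\sigma}}\frac{\Pi_\tau\bV\Pi_\sigma}{\ii(\Lambda_\tau-\Lambda_\sigma)}.
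\end{equation}
The value $\tau=0$ is included in the sum. Both $\bD$ and $\bK$ map real functions to real functions. For $\wt U=U-\bar U$ and $\wt g=g-\bar g$, define
\[
\cE=\|\wt U\|_{H^{N-1}}^2+\|\wt g\|_{N'}^2+\ep^2\|\nabla^N(\wt U,\wt g)\|^2
\]
and $\cD=\cD_1+\cD_2+\cD_3+\cD_4$, where
\begin{align*}
\cD_1&=\frac1\ep\sum_{|\alpha|\le N-1}\|\partial^\alpha\wt g\|_\nu^2+\kappa\ep\|[\wt V]\|^2,&
\cD_2&=\ep\|\nabla^N\wt g\|_\nu^2,\\
\cD_3&=\ep\|\nabla\wt V\|_{H^{N-1}}^2,&
\cD_4&=\frac1\ep\sum_{|\alpha|+|\beta|\le N,\ \beta\ne0}\|\partial^\alpha_\beta\wt g\|_\nu^2.
\end{align*}
Apart from the friction term, these functionals and their powers of $\ep$ are those of \cite{DYY}.

\subsection{Main theorem}
For a kinetic state $\mathbf F=(F,E,B)$ and a fluid state $W$ with fields $(E_W,B_W)$, put
\[
\mathrm{dist}_n(\mathbf F,W)=\Big\|\frac{F-M_W}{\sqrt\mu}\Big\|_n+\|(E-E_W,B-B_W)\|_{H^n}.
\]

\begin{theorem}\label{main}
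Assume \eqref{speeds} and let $N\ge6$. There are $N_0$, $\eta_0>0$, $\ep_0>0$ and $C$, depending only on $N$ and the physical constants, such that the following holds for all $\ep\in(0,\ep_0]$ and $\kappa\in[0,1]$.

Let $W_{\rm in}$ satisfy \eqref{con} and \eqref{data}. Let $\mathbf F_{\rm in}$ satisfy $F_{\rm in}\ge0$, the last line of \eqref{VMB}, and
\[
\mathrm{dist}_N(\mathbf F_{\rm in},W_{\rm in})\le\eta\ep.
\]
Then \eqref{VMB} has a unique global solution $\mathbf F^\ep$ with these data, and $F^\ep\ge0$. With $W^\ep$ the solution of \eqref{dEM} and $W^0$ the solution of the two-fluid Euler-Maxwell system \eqref{EM}, we have for all $t\ge0$
\begin{gather}
\cE(t)+\int_0^t\cD\,d\tau\le C\eta^2\ep^2,\label{m0}\\
\mathrm{dist}_{N-1}(\mathbf F^\ep,W^\ep)(t)\le C\eta\ep,\qquad
\mathrm{dist}_{N-1}(\mathbf F^\ep,W^0)(t)\le C\eta\ep(1+t).\label{m1}
\end{gather}
Moreover, the convergence is uniform in time:
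\begin{equation}\label{m2}
\sup_{t\ge0}\Big\{\Big\|\frac{F^\ep-M_{W^0}}{\sqrt\mu}\Big\|_{L^\infty_xL^2_v}
+\|(E^\ep-E_{W^0},B^\ep-B_{W^0})\|_{L^\infty}\Big\}\le C\eta\,\ep^{1/3}.
\end{equation}
\end{theorem}

\begin{remark}
One may take $F_{\rm in}=M_{W_{\rm in}}$ with the fields of $W_{\rm in}$. Vorticity, entropy and microscopic parts of size $\eta\ep$ are also allowed. When $\kappa=0$, the number $m_j$ only fixes the variance of $\mu_j$ and a constant in $Q_{jj}$. In that case the theorem also covers equilibria with two different temperatures.
\end{remark}

\begin{remark}
The masses must be distinct. If $m_1=m_2$, the states with $\rho_1/\rho_1^*=\rho_2/\rho_2^*$, $u_1=u_2$, $S_j=0$ and $E=B=0$ evolve by the Euler equations of a neutral gas. By Sideris \cite{Sid}, arbitrarily small irrotational data can then produce singularities, so there is no global smooth $W^0$.
\end{remark}

\begin{remark}
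Convergence uniformly in time is false in $L^2_x$. For $\ep>0$ we have $\ms N(W^\ep)\in L^1_tL^2_x$, and $\bD(\xi)$ is positive on the waves for $\xi\ne0$. Duhamel's formula then gives $\|W^\ep(t)\|\to0$ as $t\to\infty$. On the other hand, the energy identity and \eqref{f2} give $\|W^0(t)\|\approx\|W_{\rm in}\|$. We do not claim that the exponent $1/3$ in \eqref{m2} is optimal, and we do not treat interspecies collision frequencies much larger than $\ep$.
\end{remark}

\subsection{Key points of the proof}
Viscosity changes the waves by an amount of order $\eta$ in time $1/\ep$, so a global proof cannot be a perturbation of $W^0$. Viscosity also creates vorticity and entropy, which do not disperse. We therefore solve first a dissipative system that preserves \eqref{con}, and then control a remainder of size $\ep$ by energy estimates. This division of the problem is due to Rousset-Sun \cite{RS}. Averaged dissipation operators such as $\bD$ were studied by Jiang-Levermore \cite{JL}. The correction $\bK$ removes the difference $\bV-\bD$, and what is left is either integrable in time or can be paired with the dissipation.

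The main difficulty is Proposition \ref{fluid}, which does not follow from \cite{GIP}. We use space-time resonances \cite{GMS} together with rotation vector fields, as in \cite{Deng,IL}. Because of the latter, our data need more angular regularity than those of \cite{GIP}. Three observations make the argument short and insensitive to the damping.

First, we ask only for time-averaged decay in $L^\infty$. For this a weight $\la x\ra^{1/2+}$ on the profiles is enough.

Second, every quadratic term has a factor that contains the group velocity. This gives $\|\ms N(W)\|\ls t^{-3/2+}$ on average, which misses the required bound by an arbitrarily small power of $t$.

Third, any positive gain near the resonances is therefore sufficient. We need no non-degeneracy of the resonant spheres, only that there are finitely many. This, and the order of the inflection points of $\lambda_1$, follow for all parameters from the algebraic nature of the dispersion relation.

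\section{Preliminaries}\label{s4}

\subsection{Basic inequalities}
Let $0\le r\le1$ and let $a$ be a symbol of order $p$. Hardy's inequality in $\xi$ and interpolation give
\begin{equation}\label{hardy}
\||D|^{-r}f\|\ls\|\la x\ra^rf\|,\qquad\|a(D)f\|_{\cH^{n,r}}\ls\|f\|_{\cH^{n+p,r}}.
\end{equation}
Here we use that $[Y,a(D)]$ again has a symbol of order $p$. For $0\le p\le n$ we also have
\begin{equation}\label{GN}
\|Y^pf\|_{L^{2n/p}}\ls\|f\|_{L^\infty}^{1-\frac pn}\|f\|_{\cH^n}^{\frac pn},\qquad
\|f\|_{\cH^{p,r(1-p/n)}}\ls\|\la x\ra^rf\|^{1-\frac pn}\|f\|_{\cH^n}^{\frac pn}.
\end{equation}
Indeed, the fields $Y$ are divergence free. One integration by parts shows that either left-hand side $a_p$ satisfies $a_p^2\ls a_{p-1}a_{p+1}$. The first inequality implies the usual Moser product and commutator estimates in $\cH^n$.

We use three standard facts on semialgebraic functions \cite{BCR}. The class is stable under composition, inversion, differentiation and infima over semialgebraic families. A semialgebraic function of one variable that is analytic on $\R$ has finitely many zeros, unless it vanishes identically. Finally, a smooth semialgebraic function $a$ on $(0,\infty)$ has Puiseux expansions at $0$ and $\infty$, so that $|k^na^{(n)}(k)|\ls|a(k)|$ near both ends.

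In particular, a smooth, rotation covariant, semialgebraic matrix that is $O(\la\xi\ra^p)$ is a symbol of order $p$. Thus $\Pi_\sigma$ and $\nabla\Lambda_\sigma$ are symbols of order $0$.

\subsection{Dispersion relations and damping}

\begin{lemma}\label{disp}
The functions $\lambda_\sigma$ extend to analytic semialgebraic functions on $\R$, and $\lambda_\sigma(k)/k\to c_\sigma$ as $k\to\infty$ for $\sigma=1,2,3$.
\begin{itemize}
\item[(i)] For $\sigma=2,3$, the function $\lambda_\sigma$ is even, $\lambda_\sigma(0)=\omega_p$, $\lambda_\sigma>c_\sigma|k|$ and $\lambda_\sigma''>0$. For $k>0$ we have $\lambda_\sigma'\approx k/\la k\ra$.
\item[(ii)] The function $\lambda_1$ is odd, $\lambda_1'\approx1$, and $\lambda_1(k)/k$ decreases strictly on $(0,\infty)$. With $c_*=\lambda_1'(0)$ we have $\lambda_1'(k)<c_*<c_2$ for $k\ne0$. The zeros of $\lambda_1''$ are finite in number and simple.
\item[(iii)] The range of $\sum_\sigma\Pi_\sigma$ is the space defined by \eqref{con}. On the range of $\Pi_{\pm1}(\xi)$ we have $|E|\ls k|U|$ and $|[V]|\ls k^2|U|$.
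\end{itemize}
\end{lemma}

\begin{proof}
The matrix in \eqref{long} has a non-zero off-diagonal entry, so its eigenvalues are simple for all real $k$. For $k>0$ they solve $\sum_j\varpi_j^2/(\lambda^2-c_j^2k^2)=1$. Hence $c_1k<\lambda_1<c_2k<\lambda_2$, and $p=\lambda_1/k$ solves
\[
k^2=\frac{\varpi_1^2}{p^2-c_1^2}-\frac{\varpi_2^2}{c_2^2-p^2}.
\]
The right-hand side maps $(c_1,c_2)$ onto $\R$ with negative derivative. So $p$ is an even analytic function of $k$, decreasing on $[0,\infty)$ from some $c_*<c_2$ to $c_1$. It follows that $\lambda_1'=p+kp'<c_*$ for $k\ne0$. If $y$ is a unit eigenvector, then $\lambda\lambda'=k\,\mathbf Cy\cdot y$. This gives the size of $\lambda_1'$ and $\lambda_2'$.

Let $y$ be the unit eigenvector for $\lambda_2(k_0)^2$. Then $\varpi\cdot y\ne0$, and
\[
\lambda_2(k)\ge\big(k^2\mathbf Cy\cdot y+(\varpi\cdot y)^2\big)^{1/2},
\]
with equality at $k_0$. The right-hand side has positive second derivative, so $\lambda_2''(k_0)>0$. The claims for $\lambda_3$ are clear.

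Suppose that $\lambda_1''(k_0)=\lambda_1'''(k_0)=0$, and let $l(k)$ be the tangent line of $\lambda_1$ at $k_0$. Consider
\[
\det(k^2\mathbf C+\varpi\varpi^T-l^2)=(l-\lambda_1)(l+\lambda_1)(l^2-\lambda_2^2).
\]
This is a polynomial of degree at most four. It is not zero, since neither $\lambda_1$ nor $\lambda_2$ is affine. The first factor vanishes to order at least four at $k_0$. The second factor has a real zero, since its derivative is bounded below. This gives five zeros counted with multiplicity, a contradiction.

For (iii), the range of $\bA(\xi)$ lies in the eight-dimensional space \eqref{con}, on which $\bA(\xi)$ has the non-zero eigenvalues $\ii\Lambda_\sigma$. So the two spaces coincide. An eigenvector in this space satisfies
\begin{equation}\label{eig}
\Lambda_\sigma\varrho_j=-\rho_j^*\xi\cdot u_j,\qquad z_jE=\ii\Lambda_\sigma u_j+\ii c_j^2\xi\varrho_j/\rho_j^*.
\end{equation}
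For $\sigma=\pm1$ this gives $|E|\ls k|U|$. Then $\sum z_j\rho_j^*u_j=-\ii\Lambda_\sigma E$ and $\sum z_j\varrho_j=\ii\xi\cdot E$ are $O(k^2|U|)$. Since $z_1\rho_1^*=-z_2\rho_2^*$, this is the bound on $[V]$.
\end{proof}

\begin{lemma}\label{damp}
We have $\Pi_\sigma\bV\Pi_\sigma=d_\sigma(k)\Pi_\sigma$ with $k^2\la k\ra^{-2}\ls d_\sigma\ls\la k\ra^2$. The functions $e^{-td_\sigma}$ are symbols of order $0$, uniformly in $t\ge0$ and $\kappa$. On the space \eqref{con},
\begin{gather}
k|V|+\kappa^{1/2}|[V]|\ls|\bD^{1/2}U|,\qquad|\bK U|\ls\la k\ra|\bD^{1/2}U|,\label{D1}\\
\bA\bK-\bK\bA=\bV-\bD.\label{hom}
\end{gather}
Finally, $\bK$ is a symbol of order $2$, and its range satisfies $\nabla\cdot E=\sum z_j\varrho_j$ and $\nabla\cdot B=0$.
\end{lemma}

\begin{proof}
The matrices $\bA(\xi)$ and $\bV(\xi)$ commute with the group $O(2)$ fixing $\xi$, with $B$ an axial vector. This group acts trivially on the one-dimensional ranges of $\Pi_{\pm1},\Pi_{\pm2}$, and irreducibly on the two-dimensional ranges of $\Pi_{\pm3}$. By Schur's lemma $\Pi_\sigma\bV\Pi_\sigma$ is scalar, and $\bV$ does not couple the modes $\pm3$ with the modes $\pm1,\pm2$.

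For a unit vector in the range of $\Pi_\sigma$ we have $S_j=0$. So \eqref{visc} gives $d_\sigma\approx k^2|V|^2+\kappa|[V]|^2$, while \eqref{eig} and \eqref{con} give $|V|\gtrsim\la k\ra^{-1}$. This proves the bounds on $d_\sigma$ and the first part of \eqref{D1}. Next, $d_\sigma=d^0+\kappa d^1$ with $d^0>0$ and $d^1\ge0$ semialgebraic. Hence $|k^nd_\sigma^{(n)}|\ls d_\sigma$, which gives the symbol bounds for $e^{-td_\sigma}$.

Consider a non-zero term of $\bK$. If $|\sigma|,|\tau|\le1$, its denominator has size $\gtrsim k$, and $|\bV\Pi_\sigma|\ls k^2$ by Lemma \ref{disp}(iii). Otherwise the denominator has size $\gtrsim\la k\ra$, and $|\bV\Pi_\sigma|\le|\bV|^{1/2}d_\sigma^{1/2}\ls\la k\ra d_\sigma^{1/2}$. This proves the bounds on $\bK$, which is affine in $\kappa$ with semialgebraic coefficients. The identity \eqref{hom} follows from the definition.

Let $\mathcal GU=(\ii\xi\cdot E-\sum z_j\varrho_j,\ \xi\cdot B)$. Then $\mathcal G\bA=\mathcal G\bV=\mathcal G\bD=0$. By \eqref{hom}, $\mathcal G\bK\bA=0$ on the space \eqref{con}, where $\bA$ is invertible. Hence $\mathcal G\bK=0$.
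\end{proof}

\subsection{Resonances}
For an output $\sigma$ and inputs $\sigma_1,\sigma_2$ with $|\sigma_1|\ge|\sigma_2|$, the phase is
\[
\Phi(\xi,\zeta)=\Lambda_{\sigma_1}(\xi-\zeta)+\Lambda_{\sigma_2}(\zeta)-\Lambda_\sigma(\xi).
\]

\begin{lemma}\label{res}
There are a finite set $\mathcal Z\subset[0,\infty)$ containing $0$ and a number $M\ge5$ such that, for all $K\ge1$,
\[
|\Phi|+|\nabla_\zeta\Phi|\gtrsim K^{-M}
\]
whenever the following three conditions hold:
\begin{itemize}
\item $0<|\zeta|,|\xi-\zeta|\le2K$;
\item $\mathrm{dist}(|\zeta|,\mathcal Z)\ge K^{-1}$, if $|\sigma_1|\ge2$;
\item $|\xi|\ge K^{-2}$, if $|\sigma|=1$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\xi-\zeta=r_1e_1$ and $\zeta=r_2e_2$, with $e_1,e_2\in\mathbb S^2$, and allow $r_1,r_2=0$. Then $\Phi$ and $\nabla_\zeta\Phi=\lambda_{\sigma_2}'(r_2)e_2-\lambda_{\sigma_1}'(r_1)e_1$ are continuous, and the conditions define a compact set. The minimum of $|\Phi|+|\nabla_\zeta\Phi|$ on this set is a non-increasing semialgebraic function of $K$. If it is positive, it is bounded below by a power of $K$. So it suffices to exclude common zeros. Assume that $\nabla_\zeta\Phi=0$.

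\emph{Case $|\sigma_1|=|\sigma_2|=1$.} Then $\lambda_1'(r_1)=\lambda_1'(r_2)$, so $r_1,r_2$ are both zero or both positive. With $\pm$ the sign of $\sigma_1\sigma_2$ we have $e_1=\pm e_2$ and $|\xi|=|r_1\pm r_2|$. The first two terms of $\Phi$ have a sum of modulus
\[
|\lambda_1(r_1)\pm\lambda_1(r_2)|\le c_*|\xi|.
\]
If $|\sigma|\ge2$, this is less than $|\Lambda_\sigma(\xi)|$. If $|\sigma|=1$, then $\xi\ne0$ and $r_1,r_2>0$. Since $\lambda_1(k)/k$ decreases strictly, $\lambda_1$ is strictly subadditive. Hence the modulus differs from $\lambda_1(|\xi|)$. In both situations $\Phi\ne0$.

\emph{Case $|\sigma_1|\ge2$.} By Lemma \ref{disp}, $q=(\lambda_{\sigma_1}')^{-1}\circ\lambda_{\sigma_2}'$ is analytic on $\R$, and $\xi-\zeta=q(r_2)e_2$. If $\Phi=0$, then $r_2$ is a zero of the analytic semialgebraic function
\[
G(r)=\big(\lambda_{\sigma_1}(q(r))+\lambda_{\sigma_2}(r)\big)^2-\lambda_\sigma(q(r)+r)^2.
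\]
We go through the possibilities.
\begin{itemize}
\item If $|\sigma_2|,|\sigma|\ge2$, then $G(0)\in\{3\omega_p^2,-\omega_p^2\}$.
\item If $|\sigma_2|=|\sigma|=1$, then $G(0)=\lambda_{\sigma_1}(q(0))^2-\lambda_1(q(0))^2>0$.
\item If exactly one of $|\sigma_2|,|\sigma|$ equals $1$ and $|\sigma_2|<|\sigma_1|$, then $q$ is bounded. Hence $G(r)/r^2\to c_{|\sigma_2|}^2-c_{|\sigma|}^2\ne0$ as $r\to\infty$.
\item If $|\sigma|=1$ and $\sigma_1=\sigma_2$, then $G(0)=4\omega_p^2$.
\item If $|\sigma|=1$ and $\sigma_1=-\sigma_2$, then $q(r)=-r$ and $\xi=0$, which is excluded.
\end{itemize}
In the first four cases $G$ has finitely many zeros. We let $\mathcal Z$ consist of $0$ and all the non-negative ones.
\end{proof}

From now on we fix
\begin{equation}\label{par}
\delta_0=\frac1{20M},\qquad0<\gamma\le\frac{\delta_0}{100}\ \text{ with }\ \frac1\gamma\in\mathbb N,\qquad
s_0=\frac12+20\gamma,\qquad s=s_0+\gamma.
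\end{equation}

\subsection{Linear decay}

\begin{lemma}\label{lin}
There is $n_0$ such that, for $\Lambda=\Lambda_\sigma$, $t\ge2$, $0\le r\le1$ and measurable $\mathcal A\subset[0,\infty)$,
\begin{align}
\|\la x\ra f\|_{L^\infty}+\||x|^{1/2}f\|_{L^4}&\ls\|f\|_{\cH^{n_0}},\label{L0}\\
\||x|^{1/2}e^{\ii t\Lambda}f\|_{L^4}&\ls t^{-1/4}\log t\,\|f\|_{\cH^{n_0,s_0}},\label{L4}\\
\||x|e^{\ii t\Lambda}f\|_{L^\infty}&\ls\|f\|_{\cH^{n_0,s_0}}\begin{cases}t^{-1/2},&|\sigma|\ge2,\\ t^{-1/3},&|\sigma|=1,\end{cases}\label{Linf}\\
\|\mathbf 1_{\mathcal A}(|D|)f\|&\ls|\mathcal A|^{1/2}\|\la x\ra^{s_0}f\|,\label{trace}\\
\|(\nabla\Lambda(D)+x/t)e^{\ii t\Lambda}f\|_{L^2(|x|\le t)}&\ls t^{-r}\|\la x\ra^rf\|,\label{J}\\
\|\la x\ra^re^{-\ii t\Lambda}f\|&\ls\|(t+|x|)^rf\|.\label{J2}
\end{align}
\end{lemma}

\begin{proof}
The last two bounds are trivial for $r=0$. For $r=1$ they follow from $(x+t\nabla\Lambda(D))e^{\ii t\Lambda}=e^{\ii t\Lambda}x$. Interpolation gives the general case.

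For the others we reduce to one dimension by the Radon transform. Define $h(y,\omega)$ on $\R\times\mathbb S^2$ by $\hat h(k,\omega)=k\hat f(k\omega)$, $k\in\R$. Then $\|h\|\approx\|f\|$, and $\|yh\|\ls\|xf\|$ by Hardy's inequality. The map $f\mapsto h$ commutes with rotations and turns $\Delta$ into $\partial_y^2$. Since $s_0>1/2$, interpolation gives
\begin{equation}\label{h1}
\|h\|_{L^1_yL^2_\omega}\ls\|\la y\ra^{s_0}h\|\ls\|\la x\ra^{s_0}f\|.
\end{equation}
This bounds $\sup_k\|\hat h(k,\cdot)\|_{L^2_\omega}$ and proves \eqref{trace}.

Let $G(y,\omega)=\int_0^\infty e^{\ii ky+\ii t\lambda_\sigma(k)}\hat h(k,\omega)\,dk$ and $G^*(y)=\|G(y,\cdot)\|_{H^3(\mathbb S^2)}$. Up to a constant, $e^{\ii t\Lambda}f(x)$ equals $\int_{\mathbb S^2}(\partial_yG)(x\cdot\omega,\omega)\,d\omega$. We integrate by parts in $z=\omega\cdot x/|x|$ and use $H^3(\mathbb S^2)\subset C^1(\mathbb S^2)$. This gives
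\[
|x||e^{\ii t\Lambda}f(x)|\ls G^*(|x|)+G^*(-|x|)+\int_{-1}^1\frac{G^*(z|x|)}{\sqrt{1-z^2}}\,dz.
\]
By Minkowski's inequality,
\[
\||x|e^{\ii t\Lambda}f\|_{L^\infty}\ls\|G^*\|_{L^\infty(\R)},\qquad\||x|^{1/2}e^{\ii t\Lambda}f\|_{L^4}\ls\|G^*\|_{L^4(\R)}.
\]
Taking $t=0$ and using Sobolev embedding, we obtain \eqref{L0}.

Next write $G=H_t*(1-\partial_y^2)^ph$, where $H_t(y)=\int_0^\infty e^{\ii ky+\ii t\lambda_\sigma}\la k\ra^{-2p}\,dk$. Away from its zeros, $|\lambda_\sigma''|$ is bounded below by a power of $\la k\ra$. For $p$ large, this region contributes $O(t^{-1/2})$ to $H_t$ in $L^\infty$ by van der Corput's lemma, and $O(1)$ in $L^2$.

Zeros occur only for $|\sigma|=1$, and they are simple. The region at distance about $d$ from a zero contributes $O((td)^{-1/2})$ in $L^\infty$ and $O(d^{1/2})$ in $L^2$, hence $O(t^{-1/4})$ in $L^4$. The region within $t^{-1/3}$ of a zero contributes $O(t^{-1/3})$ in $L^\infty$ and $O(t^{-1/4})$ in $L^4$. We sum over dyadic $d\ge t^{-1/3}$. Young's inequality and \eqref{h1} then give \eqref{L4} and \eqref{Linf}.
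\end{proof}

\begin{lemma}\label{str}
After increasing $n_0$, the following holds. Let $T\ge2$, and let $a_t$ be a bounded measurable family of symbols of order $0$. Then
\begin{align}
\|a_t(D)e^{\ii t\Lambda_\sigma}f\|_{L^2([T,2T];L^\infty)}&\ls\log T\,\|f\|_{H^{n_0}},\label{S1}\\
\|a_t(D)e^{\ii t\Lambda_\sigma}f\|_{L^2([T,2T];L^\infty)}&\ls T^{-1/2-3\gamma}\|f\|_{\cH^{n_0,s_0}}.\label{S2}
\end{align}
\end{lemma}

\begin{proof}
Let $P_k$ be the Littlewood-Paley projection to $|\xi|\approx k\in2^{\mathbb Z}$. On such frequencies $a_t(D)$ is uniformly bounded in $L^\infty$. So it suffices to sum the norms of $e^{\ii t\Lambda_\sigma}P_kf$. Fixed powers of $k\ge1$ are absorbed by increasing $n_0$.

Let $v_k=|\lambda_\sigma'(k)|\gtrsim k/\la k\ra$. For $|\xi|\approx k$ and $\alpha\ne0$ we have $|\partial^\alpha\Lambda_\sigma|\ls v_kk^{1-|\alpha|}$. By non-stationary phase, the kernel of $e^{\ii t\Lambda_\sigma}P_k$ is
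\begin{equation}\label{ker}
O\big(k^3(1+|t|kv_k)^{-p}\big)\quad\text{for every }p,\qquad\text{if }|x|\le3c_0|t|v_k.
\end{equation}
Elsewhere the angular integration gives the same bound with $p=1$. The $TT^*$ argument and Young's inequality in time therefore yield
\begin{equation}\label{Sk}
\|e^{\ii t\Lambda_\sigma}P_kf\|_{L^2([T,2T];L^\infty)}\ls k^{1/2}\la k\ra\log T\,\|P_kf\|.
\end{equation}
This proves \eqref{S1}.

For \eqref{S2}, normalize $f$ and let $k_0=T^{-1/2+4\gamma}$. By \eqref{Sk} and \eqref{hardy}, the frequencies $k\le k_0$ contribute at most a constant times $k_0^{1+20\gamma}\log T\le T^{-1/2-4\gamma}\log T$.

For $k>k_0$ we split $f=f'+f''$, with $f'=\varphi(|x|/(c_0Tv_k))f$. Up to powers of $\la k\ra$, \eqref{Sk} bounds the contribution of $f''$ by
\[
k^{1/2}(Tk)^{-s_0}\log T\le T^{-1/2-10\gamma}\log T.
\]
In $|x|\le c_0Tv_k$ the contribution of $f'$ is $O(T^{-1})$ by \eqref{ker}, because $Tkv_k\gtrsim T^{8\gamma}$. In $|x|\ge c_0Tv_k$ we use \eqref{Linf}. It gives $(Tv_k)^{-1}\ls T^{-1/2-4\gamma}$ if $|\sigma|\ge2$. It gives $T^{-5/6}$ if $|\sigma|=1$, since then $v_k\approx1$. Summation in $k$ costs one more logarithm.
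\end{proof}

\section{Dispersive estimates}\label{s5}

In this section we prove Proposition \ref{fluid}. Fix $n=n_0+1$ and $N_0=(n+N+20)/\gamma$.

\subsection{A priori assumption}
Under \eqref{con}, the $\varrho_j$, $u_j$ and $E$ components of $\ms N$ are
\begin{equation}\label{N}
-\nabla\cdot(\varrho_ju_j),\qquad-\nabla\big(\tfrac12|u_j|^2+\pi_j(\varrho_j)\big),\qquad-\sum_jz_j\varrho_ju_j,
\end{equation}
with smooth functions $\pi_j=O(\varrho_j^2)$. The other components vanish. The expression \eqref{N} itself satisfies \eqref{con}, so \eqref{dEM} is an evolution equation in this linear space. Let $\cQ$ be the symmetric bilinear form of the quadratic part of \eqref{N}.

Local existence and uniqueness in $\cH^{N_0}$ are standard. One adds $h\Delta W$ to the equation, which keeps \eqref{con} and the energy estimate \eqref{en} below, and lets $h\to0$. For a solution on $[0,T_*]$ put $W_\sigma=\Pi_\sigma W$ and $f_\sigma=e^{-\ii t\Lambda_\sigma}W_\sigma$. Then
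\begin{equation}\label{prof}
\partial_tf_\sigma+\ep d_\sigma f_\sigma=e^{-\ii t\Lambda_\sigma}\Pi_\sigma\ms N(W).
\end{equation}
By \eqref{L0}, $\|\la x\ra\ms N(W)\|\ls\|W\|_{\cH^{N_0}}^2$. So $\la x\ra f_\sigma$ is continuous in time with values in $L^2$.

For $T=2,4,8,\dots$ let $I_T=[T,2T]\cap[0,T_*]$, and define
\[
X=\sup_{t\le T_*}\Big(\|W\|_{\cH^{N_0}}+\sum_\sigma\|\la x\ra^sf_\sigma\|\Big)
+\sup_T\sum_\sigma T^{1/2+3\gamma}\|W_\sigma\|_{L^2(I_T;L^\infty)}.
\]
We assume that $X$ is small and prove that $X\ls\eta+X^2$.

The second inequality in \eqref{GN} gives
\begin{equation}\label{X1}
\|f_\sigma(t)\|_{\cH^{n,s_0}}\ls X.
\end{equation}
Let $a$ have order at most $N+10$. Sobolev embedding, Mikhlin's theorem in $L^{2/\gamma}$ and the first inequality in \eqref{GN} give
\begin{equation}\label{X2}
\|a(D)W\|_{L^\infty}+\|YW\|_{L^\infty}\ls X^\gamma\|W\|_{L^\infty}^{1-\gamma}.
\end{equation}
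By H\"older's inequality, the integral of the right-hand side over $I_T$ is $O(T^{-\gamma}X)$. Hence its integral over $[0,T_*]$ is $O(X)$.

\subsection{Energy estimate}
Replace each rotation field by its Lie derivative, which differs from it by a constant matrix. The resulting operators commute with $\bA$ and $\bD$ and preserve \eqref{con}. Let $Z$ be obtained by applying at most $N_0$ of them to $W$, and let $w_0=\|(W,YW,\bD W)\|_{L^\infty}$. The symmetry of \eqref{EM} and the Moser estimates give
\[
\frac12\frac d{dt}(A_0Z,Z)+\ep\|\bD^{1/2}Z\|^2\le Cw_0\|W\|_{\cH^{N_0}}^2+\ep|(\bD Z,(A_0-I)Z)|,
\]
where $A_0=A_0(W)$. The matrix $A_0-I$ acts only on the fluid part. By \eqref{D1},
\[
\|\bD^{1/2}(A_0-I)Z\|\ls\|(A_0-I)Z\|_{H^1}\ls X\|\bD^{1/2}Z\|+w_0\|Z\|.
\]
So the last term can be absorbed. Since $\int w_0\,dt\ls X$ by \eqref{X2}, we obtain
\begin{equation}\label{en}
\sup_{t\le T_*}\|W\|_{\cH^{N_0}}^2+\ep\int_0^{T_*}\|\bD^{1/2}W\|_{H^{N_0}}^2\,dt\ls\eta^2.
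\end{equation}

\subsection{Estimates on the nonlinearity}
Let $t\ge2$, $0\le r\le1$ and $Z_2=e^{\ii t\Lambda}h$. We use \eqref{J} for $|x|\le t$, and $(t+|x|)^s\ls t^{s-1}|x|$ for $|x|\ge t$. For any function $Z_1$ this gives
\begin{equation}\label{P}
\begin{split}
\|(t+|x|)^sZ_1\nabla\Lambda(D)Z_2\|\ls{}&t^{s-r}\|Z_1\|_{L^\infty}\|\la x\ra^rh\|\\
&+t^{s-1}\big\||x||Z_1|(|Z_2|+|\nabla\Lambda(D)Z_2|)\big\|.
\end{split}
\end{equation}

\begin{lemma}\label{bil}
Let $Z_p=e^{\ii t\Lambda_{\sigma_p}}h_p$ with $h_p=\Pi_{\sigma_p}h_p$, $p=1,2$. Then
\begin{equation}\label{B}
\begin{split}
\|(t+|x|)^s\cQ(Z_1,Z_2)\|\ls{}&t^{s-r}\big(\|Z_1\|_{L^\infty}\|h_2\|_{\cH^{1,r}}+\|Z_2\|_{L^\infty}\|h_1\|_{\cH^{1,r}}\big)\\
&+t^{s-1}\max_{a_1,a_2}\big\||x||a_1(D)Z_1||a_2(D)Z_2|\big\|,
\end{split}
\end{equation}
where $a_1,a_2$ range over a fixed finite set of symbols of order at most $1$.
\end{lemma}

\begin{proof}
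By \eqref{N}, each term of $\cQ(Z_1,Z_2)$ is a product of a component of one argument with a first derivative or a $\varrho$-component of the other. We claim that the latter factor has the form $\nabla\Lambda_{\sigma_p}(D)\cdot a(D)Z_p$, with $a$ of order at most $1$. For $|\sigma_p|=1$ this holds because $\nabla\Lambda/|\nabla\Lambda|^2$ is a symbol of order $0$. For $|\sigma_p|\ge2$ it follows from $\xi=(k/\lambda'(k))\nabla\Lambda$ and the first identity in \eqref{eig}. Now apply \eqref{P}.
\end{proof}

\begin{lemma}\label{key}
On each $I_T$ we can write $\Pi_\sigma\ms N(W)=N'+N''$, where $N'$ and $N''$ are $O(X^2)$ in $H^{N_0-1}$ and
\begin{equation}\label{K1}
\int_{I_T}\|(t+|x|)^sN'\|\,dt\ls T^{-\gamma}X^2.
\end{equation}
Moreover, for $t\in I_T$ the function $J(t)=\int_T^te^{-\ep(t-\tau)d_\sigma}e^{-\ii\tau\Lambda_\sigma}N''(\tau)\,d\tau$ satisfies
\begin{equation}\label{K2}
\|(T+|x|)^sJ(t)\|\ls T^{s-11/10}X^2.
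\end{equation}
\end{lemma}

\begin{proof}
Call a term \emph{negligible} if it obeys the bound \eqref{K1}. By \eqref{hardy}, symbols of order $0$ preserve this property. Set
\[
R=T^{3/5},\qquad K=T^{\delta_0}\le T^{1/100}.
\]

\medskip
\noindent{\it Step 1. A rough bound.}
The cubic part of $\ms N(W)$ is $O(|W|^2|\nabla W|)$. By \eqref{L0}, its weighted norm is at most $CX(t^s\|W\|_{L^\infty}^2+X\|W\|_{L^\infty})$. So it is negligible.

To the quadratic part we apply \eqref{B} with $r=s_0$. By \eqref{X1}, the first line of \eqref{B} has time integral at most
\begin{equation}\label{first}
CT^\gamma\cdot T^{1/2}\cdot T^{-1/2-3\gamma}X^2=CT^{-2\gamma}X^2.
\end{equation}
By \eqref{L4}, the second line has time integral $O(T^{s-1/2}\log^2T\,X^2)$. Thus $\int_{I_T}\|\ms N\|\,dt\ls T^{-1/2}\log^2T\,X^2$. Interpolation with $\|\ms N\|_{\cH^{N_0-1}}\ls X^2$ gives
\begin{equation}\label{rough}
\int_{I_T}\|\ms N(W)\|_{\cH^n}\,dt\ls T^{-2/5}X^2.
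\end{equation}

\medskip
\noindent{\it Step 2. Reduction to localized linear waves.}
For every mode $\sigma$ define
\[
h_\sigma(t)=e^{-\ep(t-T)d_\sigma}\Pi_\sigma\,(1-\varphi(R|D|))\,\varphi(|D|/K)\big\{\varphi(|x|/R)f_\sigma(T)\big\},
\]
and let $W_\sigma^\flat=e^{\ii t\Lambda_\sigma}h_\sigma$, $W^\flat=\sum_\sigma W_\sigma^\flat$. By \eqref{hardy}, \eqref{X1}, Lemma \ref{damp} and \eqref{S2},
\begin{equation}\label{flat}
\|h_\sigma\|_{\cH^{n,s_0}}\ls X,\quad\|h_\sigma\|_{\cH^{n,1}}\ls T^{3/10}X,\quad
\|W_\sigma^\flat\|_{L^2(I_T;L^\infty)}\ls T^{-1/2-3\gamma}X.
\end{equation}
The three cutoffs change $f_\sigma(T)$ by $O((R^{-s_0}+K^{n-N_0})X)$ in $\cH^n$. Together with \eqref{prof} and \eqref{rough}, this gives
\[
\|W_\sigma-W_\sigma^\flat\|_{\cH^n}\ls T^{-3/10}X\quad\text{on }I_T.
\]
Apply \eqref{B} with $r=s_0$ to $\cQ(W,W)-\cQ(W^\flat,W^\flat)=\cQ(W-W^\flat,W+W^\flat)$. The first line is bounded as in \eqref{first}. In the second line we use \eqref{L0} for the first factor and \eqref{L4} for the second. Its time integral is $O(T^{s-3/10-1/4}\log T\,X^2)$. So the difference is negligible.

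It remains to treat $\Pi_\sigma\cQ(W_{\sigma_1}^\flat,W_{\sigma_2}^\flat)$, and by symmetry we may take $|\sigma_1|\ge|\sigma_2|$. Define
\begin{align*}
\psi(k)&=\prod_{k_*\in\mathcal Z}\big(1-\varphi(K(k-k_*))\big)\ \text{ if }|\sigma_1|\ge2,&\psi&=1\ \text{ otherwise},\\
\chi(k)&=1-\varphi(K^2k)\ \text{ if }|\sigma|=1,&\chi&=1\ \text{ otherwise}.
\end{align*}
We regard $\psi$ and $\chi$ as radial multipliers. Then $\chi$ is a symbol of order $0$ uniformly in $K$. The norm of $\psi$ on $\cH^{n,r}$, $0\le r\le1$, is $O(K)$. So $\psi h_{\sigma_2}$ and $\psi W_{\sigma_2}^\flat$ satisfy \eqref{flat} with an extra factor $K$.

\medskip
\noindent{\it Step 3. Inputs near a resonant sphere.}
Let $|\sigma_1|\ge2$, and apply \eqref{B} with $r=1$ to $\cQ(W_{\sigma_1}^\flat,(1-\psi)W_{\sigma_2}^\flat)$. The first line has time integral $O(KT^{s-7/10}X^2)$. In the second line we use \eqref{Linf} for the first factor and \eqref{trace} for the second. Its time integral is at most
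\[
CT^{s-1/2}K^{-1/2}X^2=CT^{21\gamma-\delta_0/2}X^2.
\]
By \eqref{par}, this term is negligible.

\medskip
\noindent{\it Step 4. Ion sound outputs of small frequency.}
Let $|\sigma|=1$. The only part of \eqref{N} that is not a derivative is the $E$-component. By Lemma \ref{disp}(iii) and self-adjointness, $\Pi_\sigma(\xi)$ is $O(|\xi|)$ on this component. Hence
\[
(1-\chi)\Pi_\sigma\cQ(W_{\sigma_1}^\flat,\psi W_{\sigma_2}^\flat)=K^{-2}a(D)\big(W_{\sigma_1}^\flat\otimes\psi W_{\sigma_2}^\flat\big),
\]
where $a$ is a symbol of order $0$ uniformly in $K$. Write $\psi=\nabla\Lambda_{\sigma_2}\cdot b$ with $b=\psi\nabla\Lambda_{\sigma_2}/|\nabla\Lambda_{\sigma_2}|^2$, and apply \eqref{P} with $r=1$ and $Z_2=b(D)W_{\sigma_2}^\flat$.

If $|\sigma_1|\ge2$, then $|b|\ls K$ and $|\nabla b|\ls K^2$, because $0\in\mathcal Z$. We then use \eqref{Linf} for $W_{\sigma_1}^\flat$ in the last term of \eqref{P}. If $|\sigma_1|=|\sigma_2|=1$, then $b$ is a fixed symbol of order $0$, and we use \eqref{L4} twice. In both cases the weighted time integral is at most
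\[
CK^{-2}\big(K^2T^{s-7/10}+KT^{s-1/2}\log^2T\big)X^2.
\]
So this term is negligible too.

\medskip
\noindent{\it Step 5. The non-resonant part.}
Let $N''$ be the sum of the remaining terms $\chi\Pi_\sigma\cQ(W_{\sigma_1}^\flat,\psi W_{\sigma_2}^\flat)$. We have proved \eqref{K1}. The bounds in $H^{N_0-1}$ hold because all the cutoffs are uniformly bounded on $H^{N_0}$.

Fix $t\in I_T$. Choose a smooth function $0\le\Theta(\tau)\le1$ supported in $[T+T^{1/10},t-T^{1/10}]$, with $|\Theta^{(p)}|\ls T^{-p/10}$, which equals $1$ on $[T,t]$ outside a set of measure at most $4T^{1/10}$. If $t-T\le4T^{1/10}$, take $\Theta=0$.

For the part of $J$ with the factor $1-\Theta$ we use \eqref{J2}, \eqref{B} with $r=1$, \eqref{L4} and \eqref{flat}. Its contribution to \eqref{K2} is at most
\[
CKT^s\big(T^{-7/10}T^{1/20}T^{-1/2}+T^{1/10}T^{-3/2}\log^2T\big)X^2\ls T^{s-11/10}X^2.
\]

The Fourier transform of the other part is a sum of integrals
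\[
\iint e^{\ii\tau\Phi(\xi,\zeta)}A(\tau,\xi,\zeta)\,d\zeta\,d\tau.
\]
On the support of $A$ we have $R^{-1}\le|\zeta|,|\xi-\zeta|\le2K$, and Lemma \ref{res} gives $|\Phi|+|\nabla_\zeta\Phi|\ge c_0T^{-1/20}$. Furthermore,
\[
|\partial_\tau^p\partial_\zeta^\alpha A|\ls T^{3}\,T^{-p/10}R^{|\alpha|}X^2,\qquad
|\partial_\zeta^\alpha\Phi|\ls R^{|\alpha|-1}\quad(\alpha\ne0).
\]
The $\zeta$-derivatives of $A$ are controlled by the localization to $|x|\le2R$ and the symbol bounds. The variable $\tau$ enters only through $\Theta$ and the damping factors $e^{-\ep\tau'd}$, where $\tau'\in\{\tau-T,t-\tau\}$. For these we use $(\ep d)^pe^{-\ep\tau'd}\ls(\tau')^{-p}\le T^{-p/10}$.

Split $A$ with the cutoff $\varphi(4c_0^{-1}T^{1/20}\Phi)$. Where $|\Phi|\gtrsim T^{-1/20}$, each integration by parts in $\tau$ gains $T^{-1/20}$. On the rest $|\nabla_\zeta\Phi|\gtrsim T^{-1/20}$, and each integration by parts in $\zeta$ gains $T^{-1}T^{1/10}R=T^{-3/10}$. So the integral is $O(T^{-10}X^2)$.

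A derivative in $\xi$ gives an integral of the same form, with an extra factor $O(T+|\xi|^{-1})$ in the bounds for $A$. Since $|\xi|\le4K$, this part of $J$ is $O(T^{-5}X^2)$ in $\cH^{0,1}$. This proves \eqref{K2}.
\end{proof}

\subsection{Proof of Proposition \ref{fluid}}
Solve \eqref{prof} by Duhamel's formula, and split the time integral into $[0,2]$ and the intervals $I_T$. The multipliers $e^{-\ep td_\sigma}$ are uniformly bounded on $\cH^{0,s}$. So \eqref{J2} and Lemma \ref{key} give
\[
\|\la x\ra^sf_\sigma(t)\|\ls\eta+X^2+\sum_TT^{-\gamma}X^2\ls\eta+X^2.
\]
By \eqref{en} and \eqref{GN}, the same bound holds for $\|f_\sigma(t)\|_{\cH^{n,s_0}}$.

On $I_T$ we have
\[
W_\sigma(t)=e^{\ii t\Lambda_\sigma}\Big\{e^{-\ep(t-T)d_\sigma}f_\sigma(T)+\int_T^te^{-\ep(t-\tau)d_\sigma}e^{-\ii\tau\Lambda_\sigma}N'\,d\tau+J(t)\Big\}.
\]
Interpolating \eqref{K1} and \eqref{K2} with the bounds in $H^{N_0-1}$, we get
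\[
\int_{I_T}\|N'\|_{H^n}\,dt\ls T^{-s+2\gamma}X^2,\qquad\|J(t)\|_{H^2}\ls T^{-21/20}X^2.
\]
We apply \eqref{S2} to the first term, \eqref{S1} and Minkowski's inequality to the second, and Sobolev embedding to the third. This gives
\[
\|W_\sigma\|_{L^2(I_T;L^\infty)}\ls T^{-1/2-3\gamma}(\eta+X^2).
\]

Thus $X\ls\eta+X^2$. By continuity the solution is global and $X\ls\eta$. Now \eqref{f1} is \eqref{en}, and the first bound in \eqref{f2} follows from \eqref{X2}. Finally, \eqref{X2} and the equation give $\|\partial_tW\|_{L^\infty}\ls\eta^\gamma\|W\|_{L^\infty}^{1-\gamma}$. Hence for $t\in I_T$,
\[
\|W(t)\|_{L^\infty}^2\ls\int_{I_T}\Big(\frac1T\|W\|_{L^\infty}^2+\eta^\gamma\|W\|_{L^\infty}^{2-\gamma}\Big)\,d\tau\ls\frac{\eta^2}T.
\]
This proves the second bound in \eqref{f2}.\qed

\section{A priori estimates}\label{s6}

We return to the kinetic system. Let $W=W^\ep$ and
\[
w(t)=\|(W,\bK W)\|_{W^{N+8,\infty}},\qquad y(t)=\|\bD^{1/2}W\|_{H^{N+20}}.
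\]
Proposition \ref{fluid}, Lemma \ref{damp} and the inequality $\|h\|_{L^\infty}\ls\|\nabla h\|_{H^1}$ give
\begin{gather}
\sup_tw+\int_0^\infty w\,dt\ls\eta,\qquad\ep\int_0^\infty y^2\,dt\ls\eta^2,\label{wy}\\
w+\|(\nabla W,\bK W,\kappa^{1/2}[W])\|_{H^{N+19}}\ls y.\label{wy2}
\end{gather}

\subsection{Estimates on the residuals}

\begin{lemma}\label{resid}
The pair $(\bar U,\bar g)$ solves \eqref{mac} and \eqref{mic} with additional terms $r_1+r_2$ and $r_3$ on the respective right-hand sides. The term $r_2$ has only fluid components, and
\begin{gather}
\int_0^\infty\|r_1\|_{H^N}\,dt\ls\eta\ep,\qquad\|r_1\|_{H^N}+\|r_3\|_{N,1/\nu}\ls\ep y,\label{r13}\\
\|r_2\|_{H^N}\ls\ep^2y,\qquad|(r_2,V')|\ls\ep^2y\big(\|\nabla V'\|+\kappa^{1/2}\|[V']\|\big)\quad\text{for all }V'\in H^1.\label{r2}
\end{gather}
\end{lemma}

\begin{proof}
Denote by $O_2$ any term whose $H^N$ norm is $O(\eta w)$. The terms below that are at least quadratic in $W$ and $\bK W$ are of this kind. By \eqref{visc} and \eqref{app}, the right-hand side of \eqref{mac} at $(\bar U,\bar g)$ equals
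\[
\bA\bar U+\ms N(W)-\ep\bV\bar U+\kappa\ep\,\ell^*L_\times\bar g+\ep O_2.
\]
On the other hand, $\partial_t\bar U=(I+\ep\bK)(\bA W+\ms N(W)-\ep\bD W)$. The linear terms of order $\ep$ cancel by \eqref{hom}. We are left with
\[
r_1=-\ep^2\bK\bD W+\ep O_2,\qquad r_2=\ep^2\bV\bK W-\kappa\ep\,\ell^*L_\times\bar g.
\]
Since $\|\bar g\|_{N,\nu}\ls\ep y$, the bounds \eqref{r2} follow from \eqref{wy2}, \eqref{visc} and Lemma \ref{coll}(iv). The pointwise bound on $r_1$ follows from \eqref{wy2}. For its time integral, \eqref{D1} gives
\[
\|\bK\bD e^{t(\bA-\ep\bD)}h\|_{H^N}\ls(1+\ep t)^{-3/2}\|h\|_{H^{N+4}}.
\]
Since $\int_0^\infty\|\ms N(W)\|_{H^{N+4}}\,dt\ls\eta^2$, Duhamel's formula yields $\int_0^\infty\|\bK\bD W\|_{H^N}\,dt\ls\eta/\ep$.

By the choice of $\bar g$ we have $\ms q(\bar V)\nabla\bar V=\ep^{-1}L_{\bar V}\bar g$. Hence
\[
r_3=\partial_t\bar g+\ms p(\bar V)(v\cdot\nabla\bar g)+\ms F(\bar E,\bar B)\bar g-\ep^{-1}\Gamma(\bar g,\bar g)-\kappa\ep\,\ms p(\bar V)\ms C(\bar V,\bar g).
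\]
Each term containing $\bar g$ is $\ep$ times an expression with a factor $\nabla\bar V$, $\nabla^2\bar V$ or $\nabla\partial_t\bar V$. By \eqref{wy2}, it is $O(\ep y)$. The remaining term involves $\ms C(\bar V,0)=L_\times\ell\bar V+O(|\bar V|^2)$. Its norm is at most $C\kappa\ep(\|[\bar V]\|_{H^N}+\eta w)\ls\ep y$.
\end{proof}

\subsection{Perturbation equations}
Let $\delta>0$ be a small constant, to be fixed in Section \ref{s7}. For the rest of this section we assume
\begin{equation}\label{apr}
\eta\le\delta,\qquad\ep\le\delta,\qquad\cE(t)\le\delta^2\ep^2.
\end{equation}
Then $\|U\|_{H^N}+\|g\|_N\ls\delta$. Put $\fa=(\cD/\ep)^{1/2}$, so that
\begin{equation}\label{aa}
\|\nabla\wt V\|_{H^{N-1}}+\kappa^{1/2}\|[\wt V]\|+\|\wt g\|_{N,\nu}+\ep^{-1}\|\wt g\|_{N',\nu}\ls\fa.
\end{equation}
All error terms will be bounded by
\[
\cR=\delta\cD+w\cE+\|r_1\|_{H^N}\cE^{1/2}+\delta^{-1}\ep^3y^2.
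\]
In particular,
\begin{equation}\label{RR}
\cE^{1/2}\fa^2+\ep\fa\,(\delta\fa+w\cE^{1/2}+\ep y)\ls\cR.
\end{equation}

Since $N\ge6$, in a product of two factors with at most $N+1$ derivatives in total, one factor has at most $N-3$. We place that factor in $L^\infty_x$. We also use
\begin{equation}\label{prod}
\|h\,h'\|_{H^p}\ls\|h\|_{H^p}\|\nabla h'\|_{H^{p-1}},\qquad p\ge2.
\end{equation}
Thus an undifferentiated factor $\wt V$ in a product is controlled by $\fa$.

Subtracting the equations for $(\bar U,\bar g)$ from \eqref{mac} and \eqref{mic} gives
\begin{align}
&\partial_t\wt U=\ms E(U)-\ms E(\bar U)-\ell^*(v\cdot\nabla\wt g)+\kappa\ep\{\ms b(V)-\ms b(\bar V)+\ell^*L_\times\wt g\}\notag\\
&\hspace{4cm}+h_1+h_2-r_1-r_2,\label{E1}\\
&\partial_t\wt g+(I-P)\,v\cdot\nabla(\ell\wt V+\wt g)+\ms F(E,B)\wt g-\ep^{-1}L\wt g=h_3-r_3.\label{E2}
\end{align}
With $\ms c(V,g)=\ms m(V)\{\ms C(V,g)-\ms C(V,0)\}-\ell^*L_\times g$, the remainders are
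\begin{align*}
h_1={}&-(\ms m(V)-\ms m(\bar V))(v\cdot\nabla\bar g)+\kappa\ep\{\ms c(V,\bar g)-\ms c(\bar V,\bar g)\},\\
h_2={}&-(\ms m(V)-\ms m(0))(v\cdot\nabla\wt g)+\kappa\ep\{\ms c(V,g)-\ms c(V,\bar g)\},\\
h_3={}&-(\ms p(V)-\ms p(0))(v\cdot\nabla\wt g)-(\ms p(V)-\ms p(\bar V))(v\cdot\nabla\bar g)\\
&-(\ms q(V)-\ms q(0))\nabla\wt V-(\ms q(V)-\ms q(\bar V))\nabla\bar V\\
&+\ep^{-1}\{(L_V-L)\wt g+(L_V-L_{\bar V})\bar g+\Gamma(g,\wt g)+\Gamma(\wt g,\bar g)\}\\
&+\kappa\ep\{\ms p(V)\ms C(V,g)-\ms p(\bar V)\ms C(\bar V,\bar g)\}-\ms F(\wt E,\wt B)\bar g.
\end{align*}

\begin{lemma}\label{rem}
Under \eqref{apr} we have
\begin{gather}
\|h_1\|_{H^{N-1}}\ls w\cE^{1/2},\qquad\|h_2\|_{H^{N-2}\cap L^{6/5}}+\ep\|h_2\|_{H^{N-1}}\ls\delta\ep\fa,\label{h12}\\
\|h_3\|_{N',1/\nu}\ls\delta\fa+w\cE^{1/2}.\label{h3}
\end{gather}
Consequently, for $|\alpha|+|\beta|\le N$ and $|\alpha|\le N-1$,
\begin{equation}\label{h4}
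\big|\big(\partial^\alpha_\beta\{h_3-r_3-\ms F(E,B)\wt g\},\partial^\alpha_\beta\wt g\big)\big|\ls\cR.
\end{equation}
\end{lemma}

\begin{proof}
Each term of $h_1$ contains $\wt V$ and $\bar g$, and we place $\bar g$ in $L^\infty_x$. Each term of $h_2$ is the product of a factor of size $\delta$ with $\wt g$ or $\nabla\wt g$. So \eqref{h12} follows from \eqref{aa}, using $L^3\times L^2$ for the $L^{6/5}$ norm.

By \eqref{prod} and \eqref{aa}, the first two lines of $h_3$ are $O(\delta\fa)$. By Lemma \ref{coll}(iii), the bracket in the third line is bounded by
\[
C\big(\delta\|\wt g\|_{N',\nu}+\ep\eta\|\nabla\wt V\|_{H^{N-1}}\big)\ls\delta\ep\fa.
\]
The bracket in the fourth line equals $(I-P)L_\times(\ell\wt V+\wt g)+O(\delta\fa)$. By Lemma \ref{coll}(iv), it contributes $O(\ep\fa)$. The last term is $O(w\cE^{1/2})$. This proves \eqref{h3}.

In the force term of \eqref{h4}, the part where all derivatives fall on $\nabla_v\wt g$ vanishes after integration in $v$. The rest is at most $C\delta\|\wt g\|_{N,\nu}\|\wt g\|_{N',\nu}\ls\delta\cD$. The other terms are covered by \eqref{h3}, \eqref{r13} and \eqref{RR}.
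\end{proof}

\subsection{Space derivatives up to order $N-1$}

\begin{lemma}\label{e1}
Let $\cE_1=\sum_{|\alpha|\le N-1}\{(A_0(V)\partial^\alpha\wt U,\partial^\alpha\wt U)+\|\partial^\alpha\wt g\|^2\}$. Then
\[
\frac d{dt}\cE_1+c_0\cD_1\le C\cR.
\]
\end{lemma}

\begin{proof}
Apply $\partial^\alpha$ to \eqref{E1} and \eqref{E2}, and pair with $A_0(V)\partial^\alpha\wt U$ and $\partial^\alpha\wt g$.

\medskip
\noindent{\it Step 1. Coupling terms and remainders.}
The operator $L$ gives the first part of $\cD_1$, and \eqref{h4} handles the right-hand side and the force in \eqref{E2}. With $A_0$ replaced by $I$, the linear transport terms cancel:
\[
(\ell^*v\cdot\nabla\partial^\alpha\wt g,\partial^\alpha\wt V)+(v\cdot\nabla\partial^\alpha(\ell\wt V+\wt g),\partial^\alpha\wt g)=0.
\]
By Lemma \ref{coll}(iv), $\kappa\ep|(L_\times\partial^\alpha\wt g,\ell\partial^\alpha\wt V)|\ls\ep\cD$.

For $h_2$ we use \eqref{h12}. If $\alpha=0$, we pair $L^{6/5}$ with $L^6$. If $\alpha\ne0$, we move one derivative onto $A_0\partial^\alpha\wt V$. Either way we get $O(\delta\ep\fa^2)$. The terms in which $A_0-I$ multiplies $\ell^*v\cdot\nabla\partial^\alpha\wt g$ or $\kappa\ep\,\ell^*L_\times\partial^\alpha\wt g$ are estimated in the same way.

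The terms $h_1$ and $r_1$ give $O(w\cE+\|r_1\|_{H^N}\cE^{1/2})$. The term $r_2$ gives $O(\ep^2y\fa)$ by \eqref{r2}. For $\alpha=0$ this uses the second bound in \eqref{r2} and $\|(A_0-I)\wt V\|\ls\delta\fa$.

\medskip
\noindent{\it Step 2. Euler-Maxwell terms.}
Write the first-order fluid part of $\ms E$ as $-\sum_pA_p(V)\partial_{x_p}V$. Integration by parts produces the matrix $\partial_tA_0+\sum_p\partial_{x_p}(A_0A_p)$, acting on the fluid part only. The matrix $A_0$ depends only on $(\varrho,S)$, whose equations do not contain the fields. By \eqref{mac} and Lemma \ref{coll}, the matrix above is therefore $O(w+\phi)$, where
\[
\phi=|\nabla\wt V|+|\nabla\wt g|_2+|\wt g|_2+\kappa|[\wt V]|+|\wt V|^2,\qquad\|\phi\|\ls\fa,\qquad\|\phi\|_{L^\infty}\ls\cE^{1/2}.
\]
We have $\int\phi|\partial^\alpha\wt V|^2\,dx\ls\cE^{1/2}\fa^2$, using $L^2\times L^3\times L^6$ when $\alpha=0$. For $\alpha\ne0$, the commutator $[\partial^\alpha,A_p(V)]\partial_{x_p}\wt V$ is $O((w+\fa)\cE^{1/2})$ in $L^2$, and $\|\partial^\alpha\wt V\|\ls\min(\cE^{1/2},\fa)$. The term $(A_p(V)-A_p(\bar V))\partial_{x_p}\bar V$ is $O(w\cE^{1/2})$ in $H^{N-1}$.

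The curl terms cancel. The electric force and the current give
\[
\sum_jz_j\big(\rho_j\partial^\alpha\wt u_j-\partial^\alpha(\rho_j\wt u_j+\wt\varrho_j\bar u_j),\partial^\alpha\wt E\big),
\]
and the magnetic force gives
\[
\sum_j\frac{z_j}c\big(\rho_j\partial^\alpha(\wt u_j\times\wt B+\wt u_j\times\bar B+\bar u_j\times\wt B),\partial^\alpha\wt u_j\big).
\]
The terms with a factor from $\bar U$ are $O(w\cE)$. The others involve $[\partial^\alpha,\wt\varrho_j]\wt u_j$ or $\wt u_j\times\wt B$. They vanish for $\alpha=0$, and they are $O(\cE^{1/2}\fa^2)$ for $\alpha\ne0$.

\medskip
\noindent{\it Step 3. Friction.}
For $\alpha\ne0$ we use $\ms b'(0)\le0$ and
\[
\|A_0(V)\partial^\alpha(\ms b(V)-\ms b(\bar V))-\ms b'(0)\partial^\alpha\wt V\|\ls\delta\fa.
\]
So these terms are at most $C\delta\cD$. For $\alpha=0$, Lemma \ref{coll}(v) gives pointwise
\begin{align*}
\la A_0(V)(\ms b(V)-\ms b(\bar V)),\wt V\ra&=\la A_0(\wt V)\ms b(\wt V),\wt V\ra+O(w|\wt V|^2)\\
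&\le-c_0|[\wt V]|^2+C|\wt V|^4+Cw|\wt V|^2.
\end{align*}
This yields the second part of $\cD_1$, since $\|\wt V\|_{L^4}^4\le\|\wt V\|_{L^3}^2\|\wt V\|_{L^6}^2\ls\delta\fa^2$. By \eqref{RR}, all the errors above are $O(\cR)$.
\end{proof}

\subsection{Space derivatives of order $N$}
As in \cite{DYY}, at the top order we use the undecomposed equation. Let $f=\ms M(V)-\sqrt\mu+g$, $\bar f=\ms M(\bar V)-\sqrt\mu+\bar g$ and $\wt f=f-\bar f$. By \eqref{prod},
\begin{equation}\label{ft}
\|\wt f-\ell\wt V-\wt g\|_{N,\nu}\ls\delta\|\nabla\wt V\|_{H^{N-1}},\qquad\|\wt f\|_N\ls\delta,\qquad\|\nabla\wt f\|_{N-1,\nu}\ls\fa.
\end{equation}

\begin{lemma}\label{e2}
Let $\cE_2=\ep^2\|\nabla^N(\wt f,\wt E,\wt B)\|^2$. Then $\frac d{dt}\cE_2+c_0\cD_2\le C\cR$.
\end{lemma}

\begin{proof}
With $\Gamma_\ep=\Gamma+\kappa\ep^2\Gamma_\times$, the function $\wt f$ solves
\begin{align*}
&\partial_t\wt f+v\cdot\nabla\wt f-(z_jm_j\wt E\cdot v\sqrt{\mu_j})_j+\ms F(E,B)\wt f+\ms F(\wt E,\wt B)\bar f\\
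&\quad=\frac1\ep L\wt f+\kappa\ep L_\times\wt f+\frac1\ep\{\Gamma_\ep(f,\wt f)+\Gamma_\ep(\wt f,\bar f)\}-\ms M'(\bar V)(r_1+r_2)-r_3.
\end{align*}
The pair $(\wt E,\wt B)$ solves Maxwell's equations with current $\sum z_j\int v\sqrt{\mu_j}\wt f_j\,dv$ and with the field part of $-r_1$ as a source. Apply $\partial^\alpha$ with $|\alpha|=N$, and pair with $\ep^2\partial^\alpha(\wt f,\wt E,\wt B)$.

The current cancels the linear term in $\wt E$, and $L_\times$ is non-positive. By \eqref{ft}, the operator $L$ gives the dissipation
\[
c_0\ep\|(I-P)\partial^\alpha\wt f\|_\nu^2\ge\tfrac12c_0\ep\|\partial^\alpha\wt g\|_\nu^2-C\delta\cD.
\]
By Lemma \ref{coll}(iii) and \eqref{ft},
\[
\|\partial^\alpha\{\Gamma_\ep(f,\wt f)+\Gamma_\ep(\wt f,\bar f)\}\|_{1/\nu}\ls(\|\bar f\|_{N,\nu}+\|\wt f\|_N)\|\nabla\wt f\|_{N-1,\nu}\ls\delta\fa.
\]
So the collision terms contribute $O(\delta\ep\fa^2)$. After the top-order part is removed by integration in $v$, the term $\ms F(E,B)\wt f$ contributes $O(\delta\ep^2\fa^2)$. The term $\ms F(\wt E,\wt B)\bar f$ contributes at most
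\[
C\ep^2w\|(\wt E,\wt B)\|_{H^N}\|\partial^\alpha\wt f\|\ls w\cE.
\]
The residuals contribute $O(\ep\|r_1\|_{H^N}\cE^{1/2}+\ep^3y\fa)$.
\end{proof}

\subsection{Dissipation of the fluid part}
We use an interaction functional of the type constructed in \cite{Duan} for one species.

\begin{lemma}\label{e3}
There is a functional $\cE_3$ with $|\cE_3|\ls\cE$ and
\[
\frac d{dt}\cE_3+c_0\cD_3\le C(\cD_1+\cD_2+\cR).
\]
\end{lemma}

\begin{proof}
Write \eqref{E1} and \eqref{E2} as $\partial_t\wt U=\bA\wt U+H_1$ and $\partial_t\wt g=-\Xi(D)\wt V+H_2$. Every term of $\ms N(U)-\ms N(\bar U)$ contains $\wt V$, except $\bar u_j\times\wt B$. So this difference is $O(\delta\fa+w\cE^{1/2})$ in $H^{N-1}$. The friction terms are $O(\ep\fa)$, and $\|\ms F(E,B)\wt g\|_{N-1,1/\nu}\ls\delta\fa$. Together with Lemmas \ref{resid} and \ref{rem}, this gives
\begin{equation}\label{HH}
\ep\int\la k\ra^{2N-2}H^2\,d\xi\ls\cD_1+\cD_2+\cR,\qquad H=|\hat H_1|+|\hat H_2|_{1/\nu}+\la k\ra|\hat g|_2.
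\end{equation}
Here and below $\hat g,\hat V,\hat u,\dots$ are the Fourier transforms of $\wt g,\wt V,\wt u,\dots$. Set
\[
X_1=k|(\hat u,\hat\vartheta)|,\qquad X_2=k|\hat\varrho|,\qquad X_3=\frac k{\la k\ra}|\hat E|,\qquad X_4=\frac{k^2}{\la k\ra^2}|\hat B|.
\]
With Hermitian products, define
\begin{align*}
I_1&=\mathrm{Re}\la\hat g,\Xi\hat V\ra,&I_2&=\sum_j\mathrm{Re}\la\hat u_j,\ii\xi\hat\varrho_j\ra,\\
I_3&=-\frac{k^2}{\la k\ra^2}\mathrm{Re}\la z_1\hat u_1,\hat E\ra,&I_4&=-\frac{k^2}{\la k\ra^4}\mathrm{Re}\la\hat E,\ii\xi\times\hat B\ra.
\end{align*}
The velocity equation reads $\partial_t\hat u_j=-\ii m_j^{-1}\xi(\hat\varrho_j/\rho_j^*+\hat\vartheta_j)+z_j\hat E+O(H)$. By Lemma \ref{damp}, $\wt U$ satisfies the two divergence conditions. Hence $\sum_j\la z_j\hat E,\ii\xi\hat\varrho_j\ra=-|\xi\cdot\hat E|^2\le0$ and $|\xi\times\hat B|=k|\hat B|$. Differentiating in time, we obtain
\begin{align*}
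\partial_tI_1+c_0X_1^2&\le CH(X_1+X_2+X_3+H),\\
\partial_tI_2+c_0X_2^2&\le C(X_1^2+H^2),\\
\partial_tI_3+c_0X_3^2&\le C(X_1^2+X_2^2+H^2+X_1X_4),\\
\partial_tI_4+c_0X_4^2&\le C(X_1^2+X_3^2+H^2).
\end{align*}
Let $I=C_1I_1+C_2I_2+C_3I_3+I_4$ with $C_1\gg C_2\gg C_3\gg1$. Then $\partial_tI+c_0\sum_pX_p^2\le CH^2$, and $|I|\ls k(|\hat U|^2+|\hat g|_2^2)$. We take $\cE_3=\ep\int\la k\ra^{2N-2}I\,d\xi$ and use \eqref{HH}.
\end{proof}

\subsection{Mixed derivatives}

\begin{lemma}\label{e4}
There is a functional $\cE_4\approx\sum_{|\alpha|+|\beta|\le N,\,\beta\ne0}\|\partial^\alpha_\beta\wt g\|^2$ with
\[
\frac d{dt}\cE_4+c_0\cD_4\le C(\cD_1+\cD_2+\cD_3+\cR).
\]
\end{lemma}

\begin{proof}
Apply $\partial^\alpha_\beta$ to \eqref{E2} and pair with $\partial^\alpha_\beta\wt g$. The term $v\cdot\nabla\partial^\alpha_\beta\wt g$ drops out. Since $|\alpha|\le N-1$, the rest of the transport term has $L^2$ norm at most
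\[
C\big(\|\nabla\wt V\|_{H^{N-1}}+\|\nabla^N\wt g\|+\ep\fa\big).
\]
By Young's inequality, it contributes a small multiple of $\ep^{-1}\|\partial^\alpha_\beta\wt g\|^2$ plus $C(\cD_2+\cD_3+\ep^2\cD)$. The force and the right-hand side are covered by \eqref{h4}. We now use Lemma \ref{coll}(i) and sum with coefficients that decrease sufficiently fast in $|\beta|$.
\end{proof}

\section{Proof of the main theorem}\label{s7}

\noindent{\it Proof of Theorem \ref{main}.}
We use the local theory of \cite{Guo03,Strain}. If $F_{\rm in}\ge0$ and $\|f(0)\|_N+\|(E,B)(0)\|_{H^N}$ is small, where $f=(F-\mu)/\sqrt\mu$, then there is a unique non-negative solution on a time interval of fixed length. On this interval the same norm is continuous and $\|f\|_{N,\nu}$ is square integrable.

The smallness threshold does not depend on $\ep$. Indeed, in the time variable $t/\ep$ the operators $Q_{jj}$ have coefficient $1$, the transport and field terms have coefficient $\ep$, and the cross collisions have coefficient $\kappa\ep^2$. The masses enter the collision geometry only through the cross collisions. Their gain and loss parts obey the bound of Lemma \ref{coll}(iii), so for small $\ep$ the collision frequency absorbs them in the iteration scheme of \cite{Guo03}.

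The vector $V(0)$ is determined by $\ell^*\ms M(V(0))=\ell^*(F_{\rm in}/\sqrt\mu)$. The hypothesis on the data therefore gives $\|U(0)-W_{\rm in}\|_{H^N}+\|g(0)\|_N\ls\eta\ep$. By \eqref{app} and \eqref{f1},
\begin{equation}\label{close}
\|\bar U-W^\ep\|_{H^N}+\|\bar g\|_N\ls\eta\ep\qquad\text{for all }t\ge0.
\end{equation}
Hence $\cE(0)\ls\eta^2\ep^2$.

Suppose that \eqref{apr} holds on $[0,T]$. Let $\cE_*=\cE_1+\cE_2+\iota_1\cE_3+\iota_2\cE_4$, with constants $1\gg\iota_1\gg\iota_2>0$. By \eqref{ft} we have $\cE_*\approx\cE$ for small $\delta$. Lemmas \ref{e1}--\ref{e4} give $\frac d{dt}\cE_*+c_0\cD\le C\cR$. We now fix $\delta$ so small that the term $\delta\cD$ in $\cR$ is absorbed. Then
\[
\frac d{dt}\cE_*+\frac{c_0}2\cD\le C\big(w\cE_*+\|r_1\|_{H^N}\cE_*^{1/2}+\ep^3y^2\big).
\]
Gronwall's inequality, \eqref{wy} and \eqref{r13} yield \eqref{m0} on $[0,T]$, with $C$ independent of $T$.

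Choose $\eta_0,\ep_0\le\delta$ small, with $C\eta_0^2\le\delta^2/2$. Then \eqref{m0} strictly improves \eqref{apr}. It also gives $\|f\|_N+\|(E,B)\|_{H^N}\ls\eta$, which is below the threshold of the local theory. By continuity, the solution is global and \eqref{m0} holds for all $t\ge0$. The first estimate in \eqref{m1} follows from \eqref{m0} and \eqref{close}.

Next we compare $W^\ep$ with $W^0$. The function $W^\ep$ solves the symmetrizable system \eqref{EM} with the source $-\ep\bD W^\ep$, which is $O(\eta\ep)$ in $H^N$. By \eqref{f2}, the $W^{N+1,\infty}$ norms of $W^\ep$ and $W^0$ have time integrals $O(\eta)$. The energy estimate for the difference, with the symmetrizer $A_0(W^0)$, therefore gives
\[
\|W^\ep(t)-W^0(t)\|_{H^N}\ls\eta\ep t.
\]
This proves the second estimate in \eqref{m1}. Together with the decay in \eqref{f2}, it gives
\[
\|W^\ep(t)-W^0(t)\|_{L^\infty}\ls\eta\min\{\ep t,(1+t)^{-1/2}\}\le\eta\,\ep^{1/3}.
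\]
Combining this with the first estimate in \eqref{m1} and Sobolev embedding, we obtain \eqref{m2}.\qed

\begin{thebibliography}{99}

\bibitem{ASR} D. Ars\'enio and L. Saint-Raymond, \emph{From the Vlasov-Maxwell-Boltzmann System to Incompressible Viscous Electro-Magneto-Hydrodynamics}, Vol.~1, European Mathematical Society, 2019; arXiv:1604.01547.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Caf} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, \emph{Comm. Pure Appl. Math.} 33 (1980).

\bibitem{Deng} Y. Deng, Multispeed Klein-Gordon systems in dimension three, \emph{Int. Math. Res. Not.} (2018).

\bibitem{Duan} R.-J. Duan, Dissipative property of the Vlasov-Maxwell-Boltzmann system with a uniform ionic background, \emph{SIAM J. Math. Anal.} 43 (2011).

\bibitem{DYY} R.-J. Duan, D.-C. Yang and H.-J. Yu, Compressible Euler-Maxwell limit for global smooth solutions to the Vlasov-Maxwell-Boltzmann system, \emph{Math. Models Methods Appl. Sci.} 33 (2023).

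\bibitem{GM} P. Germain and N. Masmoudi, Global existence for the Euler-Maxwell system, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).

\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, Global solutions for 3D quadratic Schr\"odinger equations, \emph{Int. Math. Res. Not.} (2009).

\bibitem{Guo98} Y. Guo, Smooth irrotational flows in the large to the Euler-Poisson system in $\R^{3+1}$, \emph{Comm. Math. Phys.} 195 (1998).

\bibitem{Guo03} Y. Guo, The Vlasov-Maxwell-Boltzmann system near Maxwellians, \emph{Invent. Math.} 153 (2003).

\bibitem{GIP} Y. Guo, A. D. Ionescu and B. Pausader, Global solutions of the Euler-Maxwell two-fluid system in 3D, \emph{Ann. of Math.} 183 (2016).

\bibitem{GJ} Y. Guo and J. Jang, Global Hilbert expansion for the Vlasov-Poisson-Boltzmann system, \emph{Comm. Math. Phys.} 299 (2010).

\bibitem{GP} Y. Guo and B. Pausader, Global smooth ion dynamics in the Euler-Poisson system, \emph{Comm. Math. Phys.} 303 (2011).

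\bibitem{GX} Y. Guo and Q. Xiao, Global Hilbert expansion for the relativistic Vlasov-Maxwell-Boltzmann system, \emph{Comm. Math. Phys.} 384 (2021).

\bibitem{IL} A. D. Ionescu and V. Lie, Long term regularity of the one-fluid Euler-Maxwell system in 3D with vorticity, \emph{Adv. Math.} 325 (2018).

\bibitem{IP} A. D. Ionescu and B. Pausader, Global solutions of quasilinear systems of Klein-Gordon equations in 3D, \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem{JL} N. Jiang and C. D. Levermore, Weakly nonlinear-dissipative approximations of hyperbolic-parabolic systems with entropy, \emph{Arch. Ration. Mech. Anal.} 201 (2011).

\bibitem{LLXZ} Y. Lei, S. Liu, Q. Xiao and H. Zhao, Global Hilbert expansion for some non-relativistic kinetic equations, arXiv:2310.11745.

\bibitem{LW} F. Li and Y. Wang, Global Hilbert expansion for the ionic Vlasov-Poisson-Boltzmann system, arXiv:2601.02006.

\bibitem{LWW} Y. Li, G. Wang and T. Wu, Hydrodynamic limit of the Vlasov-Poisson-Boltzmann system for gas mixture, arXiv:2601.21245.

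\bibitem{LYY} T.-P. Liu, T. Yang and S.-H. Yu, Energy method for Boltzmann equation, \emph{Phys. D} 188 (2004).

\bibitem{RS} F. Rousset and C. Sun, Stability of equilibria uniformly in the inviscid limit for the Navier-Stokes-Poisson system, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38 (2021).

\bibitem{Sid} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids, \emph{Comm. Math. Phys.} 101 (1985).

\bibitem{Strain} R. M. Strain, The Vlasov-Maxwell-Boltzmann system in the whole space, \emph{Comm. Math. Phys.} 268 (2006).

\end{thebibliography}

\end{document}
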